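\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{proposition}{Proposition}[section]
\newtheorem{corollary}[proposition]{Corollary}
\newtheorem{lemma}[proposition]{Lemma}
\newtheorem{theorem}[proposition]{Theorem}
\theoremstyle{definition}
\newtheorem{definition}[proposition]{Definition}
\newtheorem{remark}[proposition]{Remark}
\newcommand{\R}{\mathbf{R}}
\newcommand{\C}{\mathbf{C}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\supp}{supp}

\title{The inverse spectral problem for the cubic string\\
with an arbitrary mass distribution}
\author{Claude}
\date{Autonomous unpublished manuscript}

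\begin{document}
\maketitle

\begin{abstract}
The inverse spectral problem for the cubic string $-\phi'''=zm\phi$ has been
solved when $m$ consists of finitely many positive point masses. We solve it
for every positive Borel measure on an interval $(-\infty,L)$ whose second
moment converges at $-\infty$. The spectral data determine the string up to
a translation, and we describe all data that occur. In particular, Krein's
theorem holds for the cubic string: strings on a half-line correspond
homeomorphically to Stieltjes functions. The theorem of Kohlenberg, Lundmark
and Szmigielski on Neumann-like boundary conditions extends to all finite
positive measures with finite second moment, the only new constraint on the
data being $\sum1/\lambda_k<\infty$. A parallel result holds for the spectral
problem of the Degasperis--Procesi equation with an arbitrary finite positive
momentum measure.
\end{abstract}

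\section{Introduction}

The subject of this paper is the nonselfadjoint spectral problem
\begin{equation}\label{eq:problem}
 -\phi'''(x)=zm(x)\phi(x)\quad\text{for $x<L$},\qquad
 \phi'(-\infty)=\phi''(-\infty)=0,
\end{equation}
known as the cubic string. Here $m$ is a positive Borel measure, and one more
condition is imposed at the right end. When $m$ is small enough there, it is
the Neumann-like condition $\phi''(\infty)=0$ if $L=\infty$, and the
Dirichlet-like condition $\phi(L)=0$ if $L<\infty$. In general it is encoded in
the choice of a Weyl solution. We ask which spectral data occur, and whether
they determine $L$ and $m$.

The problem comes from the equation $m_t+m_xu+3mu_x=0$. With $m=u-u_{xx}$ this
is the Degasperis--Procesi (DP) equation, and with $m=u_{xx}$ it is its
high-frequency limit, the derivative Burgers equation. In both cases the
spatial part of the Lax pair can be written as a cubic string
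\cite{dhh,ls,kls}. For finitely many point masses, Lundmark and Szmigielski
\cite{ls} solved the Dirichlet-like inverse problem, and Kohlenberg, Lundmark
and Szmigielski \cite{kls} solved the Neumann-like one. The main theorem of
\cite{kls} says that $n$ positive masses, taken up to translation, correspond
bijectively to their total mass, $n-1$ distinct positive eigenvalues and $n-1$
negative residues.

Later work has added further boundary conditions and Cauchy biorthogonal
polynomials \cite{bgs}, the dual cubic string \cite{hls,chang}, and the
associated Hermite--Pad\'e theory \cite{lms}; see the survey \cite{view}. As
far as we know, the inverse theorems in this line of work all concern finitely
many masses. There is also an extensive inverse theory for higher order
operators \cite{yurko,bondarenko}, and a scattering theory for a step-like
cubic string \cite{zolotarev}. It rests on asymptotics of solutions for large
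$z$, which are not available for a general measure.

Much more is known for the ordinary string $-\phi''=zm\phi$:
\begin{center}
\begin{tabular}{l|c|c}
 & ordinary string & cubic string\\ \hline
 finitely many masses & Stieltjes, Krein & \cite{ls,kls,bgs}\\ \hline
 any mass, regular left end & Krein, de Branges & Corollary~\ref{cor:krein}\\ \hline
 singular ends, $\sum1/\lambda_k<\infty$ & Eckhardt &
   Corollaries~\ref{cor:neumann}, \ref{cor:dirichlet}\\ \hline
 singular left end, any spectrum & Kotani &
   Theorems~\ref{thm:unique}, \ref{thm:exist}
\end{tabular}
\end{center}
Krein's theorem \cite{kk,dm} is a bijection between strings on a half-line and
Stieltjes functions. Its uniqueness part depends on the ordering theorem of
de Branges \cite{db}, and its continuity is due to Kasahara \cite{kasahara}.
Kotani \cite{kotani75} proved uniqueness for strings with an entrance boundary
at $-\infty$, and existence for spectral measures of polynomial growth. He
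notes in \cite{kotani13} that no suitable description of all their spectral
measures was known. Eckhardt \cite{eckhardt} gave one for strings with trace
class resolvent.

We prove the results in the last three rows for the cubic string. The only
assumption is that $\int(1+x^2)\,dm$ converges at $-\infty$. This is necessary
for \eqref{eq:problem} to have a solution tending to $1$ at $-\infty$ for some
real $z\neq0$, as three integrations show. To such a string we attach a
positive measure $\mu$ on $(0,\infty)$ and a number $c\ge0$. Let $\cP$ be the
class of finite or infinite products $\prod(1-z/\kappa_k)$ with $\kappa_k>0$
and $\sum1/\kappa_k<\infty$. The main result is the following.
\begin{quote}\itshape
The map $(L,m)\mapsto(\mu,c)$ is a bijection from strings modulo translations
onto the pairs consisting of a number $c\ge0$ and a locally finite positive
measure $\mu$ on $(0,\infty)$ such that
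\begin{equation}\label{eq:admissible}
 \iint_{(0,1]^2}\frac{d\mu(\lambda)\,d\mu(\kappa)}{\lambda+\kappa}<\infty,
 \qquad
 \int_1^\infty\frac{\Theta(\lambda)^2}{\Theta(-\lambda)}\,d\mu(\lambda)<\infty
 \quad\text{for some $\Theta\in\cP$}.
\end{equation}
\end{quote}
We do not treat signed measures, and the determinantal formulas of the discrete
case have no counterpart here.

Uniqueness is proved through an ordering theorem. The device of two auxiliary
entire functions that cannot both be large is due to de Branges; see \cite{abb}
for its use outside de Branges spaces. For the cubic string the resolvent is
controlled in only one half-plane, so the device requires functions of order
less than $1/2$, whereas a singular end produces functions of order up to $1$.
The main new step, Proposition~\ref{prop:growth}, shows that this excess growth
cancels between two strings with the same data. The same estimate supplies the
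compactness needed for existence.

Sections~\ref{sec:strings} and~\ref{sec:forward} contain the direct theory,
Section~\ref{sec:inverse} the inverse theory, and Section~\ref{sec:special} the
special cases. The paper does not rely on the earlier results for the discrete
cubic string. The function theory that we use is collected in two appendices.

\section{Strings and Weyl functions}\label{sec:strings}

Throughout, $C$ denotes constants that may change from line to line, and
\[
 \Omega=\C\setminus[0,\infty),\qquad D(z)=\frac{1+|z|^2}{|\im z|},\qquad
 \omega(z)=\frac{z}{(1+z)^2}.
\]

\begin{definition}
A \emph{string} is a pair $(L,m)$, where $-\infty<L\le\infty$ and $m$ is a
positive Borel measure on $(-\infty,L)$ with
$\int_{(-\infty,b)}(1+x^2)\,dm<\infty$ for all $b<L$. The \emph{null string}
$(\infty,0)$ is not counted as a string. A string is \emph{regular} if $L\ge0$
and $m$ vanishes on $(-\infty,0)$, and \emph{finite} if in addition $m$
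consists of finitely many atoms.
\end{definition}

We write $(E_z)$ for the equation $u'''=zum$, so that the equation in
\eqref{eq:problem} is $(E_{-z})$. It means that $u$ and $u'$ are locally
absolutely continuous, $u''$ is left continuous, and $du''=zu\,dm$. Put
\[
 [u,y]=uy''-u'y'+u''y,\qquad Q(u)=[u,\bar u],\qquad \{u,y\}=u'y-uy'.
\]
If $u'''=(zu+f)m$ and $y'''=(\zeta y+g)m$, then
\begin{equation}\label{eq:lagrange}
 d[u,y]=\bigl((z+\zeta)uy+fy+ug\bigr)\,dm .
\end{equation}
If $u$ and $y$ solve $(E_z)$, then $\{u,y\}'=u''y-uy''$ and
$\{u,y\}''=u''y'-u'y''$, so $\{u,y\}$ solves $(E_{-z})$. For fixed $u\ne0$, the
functions $\{u,y\}$ fill the plane of those solutions of $(E_{-z})$ whose
bracket with $u$ is zero.

The solution of \eqref{eq:problem} that tends to $1$ at $-\infty$ is defined by
\begin{equation}\label{eq:theta}
 \theta(x,z)=1-\frac z2\int_{(-\infty,x)}(x-t)^2\theta(t,z)\,dm(t).
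\end{equation}
We also set $q(x)=\frac12\int_{(-\infty,x)}(x-t)^2\,dm(t)$.

\begin{lemma}\label{lem:ode}
\begin{enumerate}
\item[(i)] $\theta$ is entire in $z$, $|\theta(x,z)|\le e^{|z|q(x)}$, and
$\theta=1-zq(x)+O(z^2)$. The transition matrix of $(E_z)$ over a compact
interval is entire and $O(\exp C|z|^{1/3})$.
\item[(ii)] As $x\to-\infty$ we have $\theta\to1$, $x\theta'\to0$ and
$x^2\theta''\to0$. A solution of $(E_{-z})$ that is bounded near $-\infty$ is a
multiple of $\theta$. Every solution of $(E_z)$ satisfies $u=O(x^2)$ and
$u''(-\infty)=[u,\theta(\cdot,z)]$.
\item[(iii)] If $u''(-\infty)=0$, then $u=O(|x|)$, $u'(-\infty)$ exists and
$xu''\to0$. For two such solutions, with equal or different $z$, we have
$[u,y]\to-u'(-\infty)y'(-\infty)$.
\end{enumerate}
\end{lemma}

\begin{proof}
The $n$th coefficient in the Neumann series of \eqref{eq:theta} is at most
$q(x)^n/n!$. On a compact interval, the product of the $n-1$ squared gaps
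between $n$ points is at most $(C/n)^{2(n-1)}$, and the ordering of the points
contributes $1/n!$. This gives (i).

The asymptotics of $\theta$ follow from \eqref{eq:theta}. A bounded solution,
integrated three times from $-\infty$, satisfies \eqref{eq:theta} with $1$
replaced by a constant. Gronwall's inequality for $u/(1+x^2)$ gives $u=O(x^2)$.
Hence $u''$ converges, and its limit is that of the constant $[u,\theta]$.
In (iii) we have $u=\{\theta(\cdot,z),y\}$ for a solution $y$ of $(E_{-z})$,
and the claims follow from (ii).
\end{proof}

\begin{definition}
For $z<0$, a solution of $(E_z)$ is \emph{decaying} if $u\ge0$, $u'\le0$,
$u''\ge0$, and, in case $L<\infty$, $u(L-)=u'(L-)=0$.
\end{definition}

Near $L$, the functions $u$ and $u''$ are then bounded, and $u',u''\to0$ if
$L=\infty$. So any two decaying solutions satisfy $[u,y](L-)=0$. Since $Q(u)$
decreases to $0$, we have
\begin{equation}\label{eq:cone}
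 u'^2\le2uu''.
\end{equation}
A decaying solution is determined by $u''(-\infty)$. Indeed, for the difference
$y$ of two of them, \eqref{eq:lagrange} and Lemma~\ref{lem:ode} give
$y'(-\infty)^2=2z\int y^2\,dm$. Both sides must vanish, so $y$ is constant, and
it is zero because $m\ne0$ or $L<\infty$.

For a regular string, let $\psi$ be the decaying solution with $\psi''(0)=1$,
whose existence we are about to prove. The \emph{Weyl functions} are
\[
 Z(z)=\psi(0,z),\qquad W(z)=-\psi'(0,z).
\]
Up to the reflection $x\mapsto-x$ they are those of \cite{kls}, where the
relation
\begin{equation}\label{eq:ZW}
 Z(z)+Z(-z)=W(z)W(-z)
\end{equation}
was found. The next proposition contains the bijection of \cite{kls}, apart
from uniqueness. We prove it by the algorithm of Stieltjes.

\begin{proposition}\label{prop:finite}
The Weyl functions of finite strings are exactly the pairs of rational
Stieltjes functions satisfying \eqref{eq:ZW}. Every rational Stieltjes function
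$Z$ belongs to such a pair.
\end{proposition}

\begin{proof}
For all real $l$ and $t$, the transformations
\[
 (Z,W)\mapsto(Z+lW+l^2/2,\;W+l),\qquad (Z,W)\mapsto\frac{(Z,W)}{1-tzZ}
\]
preserve \eqref{eq:ZW}. For $l,t\ge0$ they insert an empty interval of length
$l$, or a mass $t$, at the left end. Every finite string is built in this way
from the string with $L=0$, for which $(Z,W)=(0,0)$, or from a single mass $t$
with $L=\infty$, for which $(Z,W)=(-1/(tz),0)$.

Relation \eqref{eq:ZW} shows that $Z(\infty)=W(\infty)^2/2$ and that residues
at $\lambda>0$ satisfy $\operatorname{res}Z=W(-\lambda)\operatorname{res}W$. So
the first transformation preserves the Stieltjes property of the pair if
$l\ge-W(\infty)$. The second does so whenever the new function $\tilde Z$ is a
Stieltjes function. Indeed, $\tilde W=W\tilde Z/Z$ is identically zero, or else
positive on the negative axis with poles only in $[0,\infty)$. By
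\eqref{eq:ZW} it is finite at $0$ and at $\infty$, and its poles are simple
with residues of the right sign. In particular this applies when $t\ge0$.

Conversely, given a pair, take $l=-W(\infty)$, so that $Z(\infty)=0$. If
$Z\not\equiv0$, let $1/t=\lim_{z\to\infty}(-zZ)$. Then either $Z=-1/(tz)$, or
$Z/(1+tzZ)$ is a Stieltjes function with fewer poles. Iterating, we reach one
of the two initial strings.

Finally, if $Z$ is given, then $Z(z)+Z(-z)$ is a rational Stieltjes function of
$z^2$. Unless it vanishes identically, its zeros $\kappa_k^2$ interlace its
poles $\lambda_k^2$, and a positive multiple of
$\prod(\kappa_k-z)/\prod(\lambda_k-z)$ serves as $W$.
\end{proof}

We identify a regular string with the function $m(x)=m([0,x))$ for $x>0$,
extended by $\infty$ for $x>L$. Convergence means convergence in $[0,\infty]$
at the points of continuity. With the null string added this is a compact
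metrizable space, by Helly's theorem, and the finite strings are dense in it.
By the Arzel\`a--Ascoli theorem and the Volterra equation, solutions with
convergent initial data converge locally uniformly on $[0,L)$ together with
their first derivatives, and the second derivatives converge outside the atoms.

\begin{theorem}\label{thm:regular}
Every regular string has Weyl functions. They extend to Stieltjes functions
that satisfy \eqref{eq:ZW} and depend continuously on the string, and
$Z(-1)\to\infty$ if the string tends to the null string. The solution $\psi$
with data $(Z,-W,1)$ at $0$ satisfies $Q(\psi)\ge0$ for $\re z<0$. Every
Stieltjes function occurs as $Z$, and $Z$ determines $W$.
\end{theorem}

\begin{proof}
Let $z<0$. If $\psi$ exists, then $0\le\psi''\le1$, so $\sqrt{2\psi}$ is
$1$-Lipschitz by \eqref{eq:cone}. Also $|z|\int\psi\,dm\le1$. Hence
\begin{equation}\label{eq:apriori}
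 \sqrt{2\psi(x)}\le(b-x)^++\bigl(2/(|z|m(b))\bigr)^{1/2}\qquad(b>0).
\end{equation}
Suppose that strings for which $\psi_n$ exists converge to a string. By
\eqref{eq:apriori} and \eqref{eq:cone}, $Z_n(z)$ and $W_n(z)$ are bounded. Any
limit of the $\psi_n$ solves the limiting equation and has the right signs. It
satisfies the condition at a finite $L$, by \eqref{eq:apriori} with
$b\downarrow L$. So it is the unique decaying solution. Applied to finite
strings this proves existence, and applied once more it proves continuity. The
Stieltjes property, \eqref{eq:ZW} and $Q(\psi)\ge0$ pass to the limit from
finite strings, for which the last property follows from \eqref{eq:lagrange}.

If the limit is the null string and $Z_n(-1)$ has a bounded subsequence, we
obtain a polynomial with $\psi''=1$ and $\psi'\le0$ on $[0,\infty)$, which is
impossible. Since the rational Stieltjes functions are dense, compactness now
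shows that every Stieltjes function occurs.

Finally, suppose that two nonzero Stieltjes functions $W_1,W_2$ satisfy
\eqref{eq:ZW} with the same $Z$. Then $h=\log(W_1/W_2)$ satisfies
$h(-z)=-h(z)$, so it extends to $\C\setminus\{0\}$. Its imaginary part is
bounded, so it is constant, and hence zero. If one $W_j$ is zero, so is the
other.
\end{proof}

\section{The forward spectral problem}\label{sec:forward}

We now consider arbitrary strings. The class $\cA$ of functions with bounded
argument, and the \emph{jump} of an analytic function across the real axis, are
defined in Appendix~\ref{app:facts}.

\begin{lemma}\label{lem:theta}
For every $x<L$ we have $\theta(x,\cdot)\in\cP$, and the reciprocals of the
zeros sum to $q(x)$. The functions $\theta'/\theta$ and $\theta''/\theta$
belong to $\cA$, and $\theta'^2\le2\theta\theta''$ for $z<0$.
\end{lemma}

\begin{proof}
Suppose that $m$ is nonzero and consists of finitely many atoms in
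$(-\infty,x)$. Then $t\mapsto\theta(x-t,z)$ is a decaying solution of the
reflected finite string, whose Weyl functions are $\theta/\theta''$ and
$\theta'/\theta''$. This proves the lemma in that case. The general case
follows by truncating and discretizing $m$, except that the limit $\theta$ has
the form $e^{-\gamma z}\Theta$ with $\gamma\ge0$ and $\Theta\in\cP$. By
Lemma~\ref{lem:ode}, $\log\theta(x,-r)\le rq(b)+O(r^{1/3})$ for every $b<x$.
Since $q(-\infty)=0$, we get $\gamma=0$.
\end{proof}

\begin{theorem}\label{thm:weyl}
There is a unique solution $\psi(x,z)$ of $(E_z)$ that is analytic in
$z\in\Omega$, decaying for $z<0$, and normalized by $[\psi,\theta]=1$. It
satisfies $[\psi(\cdot,z),\psi(\cdot,-z)]=0$ for $z\notin\R$, and
$Q(\psi)\ge0$ for $\re z<0$. For each $x$ the functions $-\psi'/\psi$,
$\psi''/\psi$ and $G=\psi\theta\neq0$ belong to $\cA$. Moreover, locally
uniformly in $x$,
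\begin{equation}\label{eq:c}
 \lim_{z\uparrow0}\bigl(-z\psi(x,z)\bigr)=c:=
 \begin{cases}1/m(\R)&\text{if $L=\infty$},\\0&\text{if $L<\infty$}.\end{cases}
\end{equation}
\end{theorem}

\begin{proof}
Fix $x<L$. Let $Z_x\not\equiv0$ and $W_x$ be the Weyl functions of the part of
the string in $[x,L)$. Let $\varphi$ be the solution with data
$(1,-W_x/Z_x,1/Z_x)$ at $x$, read as $(1,0,0)$ if that part is null. It is
decaying for $z<0$. The function
\begin{equation}\label{eq:Lambda}
 \Lambda(z)=\frac{[\varphi,\theta]}{\theta(x,z)}
 =\frac{\theta''}{\theta}+\frac{\theta'}{\theta}\frac{W_x}{Z_x}+\frac1{Z_x}
\end{equation}
is analytic in $\Omega$ and positive for $z<0$.

If $\supp m$ is bounded below, then Theorem~\ref{thm:regular} provides $\psi$.
It is a multiple of $\varphi$, so $\Lambda=1/G$ has no zeros in $\Omega$.
Adding a mass $t\ge0$ at $x$ replaces $\Lambda$ by $\Lambda-tz$, which
therefore has no zeros either. Thus $-\Lambda/z$ omits $(-\infty,0]$. By
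Hurwitz's theorem the same is true for any string, since $\Lambda$ is the limit
of the corresponding functions for the truncations $m|_{[-n,L)}$. Hence we can
put $\psi=\varphi/(\theta(x,z)\Lambda(z))$, and $G=1/\Lambda\in\cA$. The
remaining properties, except \eqref{eq:c}, are those of $Z_x$ and $W_x$.

For $z<0$ we have $\psi''\le\psi''(-\infty)=1$, so $\sqrt{2\psi}$ is
$1$-Lipschitz. If $L<\infty$, this gives $\psi\le(L-x)^2/2$. If $L=\infty$,
then $|z|\int\psi\,dm=1$, and $\sqrt{|z|\psi(x)}-\sqrt{|z|\psi(0)}\to0$ locally
uniformly. Now \eqref{eq:c} follows from Fatou's lemma if $m(\R)=\infty$. If
$m(\R)<\infty$ it follows by dominated convergence, since
$\psi(x)\le2\psi(0)+x^2$.
\end{proof}

We need a third solution, which solves $(E_{-z})$:
\[
 \chi(x,z)=\theta'(x,-z)\psi(x,z)-\theta(x,-z)\psi'(x,z),\qquad z\in\Omega.
\]
By Lemma~\ref{lem:ode}, $\chi'(-\infty)=-1$ and $\chi''(-\infty)=0$. Also
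$[\psi,\chi]=0$.

Call an estimate at the point $x$ \emph{uniform} if its constants depend on the
string and on $x$ only through a bound for $|\log G(x,-1)|$. At $z=-1$ the
terms of \eqref{eq:Lambda} are nonnegative. With \eqref{eq:cone} and
Lemma~\ref{lem:theta}, this bounds all four quotients $\theta^{(i)}/\theta$,
$\psi^{(i)}/\psi$ ($i=1,2$) there. So Lemma~\ref{lem:harnack} gives, for
nonreal $z$ and $i=0,1,2$, the uniform estimates
\begin{equation}\label{eq:bounds}
 \bigl|\log|G|\bigr|\le C\log D,\quad
 |\theta^{(i)}|\le D^C|\theta(z)|,\quad
 |\psi^{(i)}|\le\frac{D^C}{|\theta(z)|},\quad
 |\chi^{(i)}|\le D^C\Bigl|\frac{\theta(-z)}{\theta(z)}\Bigr|.
\end{equation}
Here and below, $\theta(z)$ stands for $\theta(x,z)$. The first three estimates
also hold for $z<0$, with $1/\omega(|z|)$ in place of $D$.

\begin{theorem}\label{thm:mu}
There is a unique locally finite positive measure $\mu$ on $(0,\infty)$ such
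that, for all $x$ and $i=0,1,2$, in the right half-plane
\begin{equation}\label{eq:jumps}
 \chi^{(i)}(x,\cdot)\ \text{has jump}\ \theta^{(i)}(x,\lambda)\,\mu,\qquad
 \psi^{(i)}(x,\cdot)\ \text{has jump}\ \chi^{(i)}(x,-\lambda)\,\mu .
\end{equation}
It satisfies \eqref{eq:admissible}, and with uniform $K$ and $C$,
\begin{equation}\label{eq:tempered}
 \int\omega(\lambda)^K\,
 \frac{\theta^{(i)}(x,\lambda)^2}{\theta(x,-\lambda)}\,d\mu(\lambda)\le C .
\end{equation}
\end{theorem}

\begin{proof}
Uniqueness holds because $(\theta,\theta',\theta'')$ never vanishes. Consider
first a regular string, and let $y_1,y_2$ solve $(E_z)$ with data $(0,1,0)$ and
$(0,0,1)$ at $0$. Then
\[
 \psi=Z(z)\theta(x,-z)-W(z)y_1(x,z)+y_2(x,z),\qquad
 \chi=W(z)\theta(x,z)-y_1(x,-z).
\]
Let $\mu$ be the measure representing $W$. It has no atom at $0$, since
$W^2\le2Z$ on the negative axis. By \eqref{eq:ZW} and \eqref{eq:c}, the measure
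representing $Z$ is $c\delta_0+W(-\lambda)\mu$. So \eqref{eq:jumps} holds, and
it even holds in the whole plane if $c\delta_0$ is added to the jump of $\psi$.

The function $\theta^{(i)}(z)\chi^{(i)}(z)/\theta(-z)$ is bounded by $D^C$, and
its jump is the positive measure $(\theta^{(i)})^2\mu/\theta(-\lambda)$. After
a dilation, Lemma~\ref{lem:jump} bounds the mass of $[a,2a]$ by
$C(a+1/a)^C$. Summing over $a=2^j$, $j\in\mathbf Z$, gives \eqref{eq:tempered}.

Next choose $\varepsilon$, depending only on a bound for $q(x)$, such that
$|\theta(z)-1|\le1/2$ for $|z|\le4\varepsilon$. Lemma~\ref{lem:jump} applied to
$\chi$ gives $\mu((0,3\varepsilon])\le C$ and
\begin{equation}\label{eq:chi0}
 \chi(x,-\lambda)=\int_{(0,3\varepsilon]}
 \frac{\theta(\kappa)\,d\mu(\kappa)}{\kappa+\lambda}+O(1),
 \qquad0<\lambda\le2\varepsilon .
\end{equation}
So the negative part of the jump of $\psi$ is bounded there. The same lemma
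then gives $\int_{(0,\varepsilon]}|\chi(x,-\lambda)|\,d\mu\le C$ and
\begin{equation}\label{eq:psi0}
 \psi(x,z)=-\frac cz+\int_{(0,\varepsilon]}
 \frac{\chi(x,-\lambda)\,d\mu(\lambda)}{\lambda-z}+O(1),
 \qquad|z|\le\varepsilon/2 .
\end{equation}
In particular
$\iint_{(0,\varepsilon]^2}(\lambda+\kappa)^{-1}d\mu\,d\mu\le C$. These
constants depend only on bounds for $q(x)$ and $|\log G(x,-1)|$.

For a general string, apply this to the truncations $m|_{[-n,L)}$. Their
solutions $\theta_n,\psi_n,\chi_n$ converge to $\theta,\psi,\chi$. By
\eqref{eq:tempered}, the measures $\mu_n$ are locally bounded on $(0,\infty)$.
Since $\theta_n\to\theta\not\equiv0$, we have locally
$1/|\theta_n|\le C|\im z|^{-C}$. Thus \eqref{eq:bounds} and
Lemma~\ref{lem:jump} show that a vague limit $\mu$ satisfies \eqref{eq:jumps}.
Fatou's lemma gives \eqref{eq:tempered} and the first condition in
\eqref{eq:admissible}. The second holds with $\Theta(z)=\theta(z)\cos\sqrt z$.
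\end{proof}

\begin{definition}
The pair $(\mu,c)$ is the \emph{spectral data} of the string.
\end{definition}

Translations do not change the spectral data. If $m=0$, then $(\mu,c)=(0,0)$.

We end this section with a substitute for Parseval's identity. It is a version
of the functional model of a dissipative operator \cite{nf}. Let $L^2_c$ consist
of the functions in $L^2(m)$ with compact support in $(-\infty,L)$. For
$f\in L^2_c$ put
\[
 F_f(z)=\int f\theta\,dm,\qquad \Psi_f(z)=\int f\psi\,dm,\qquad
 B_f(z)=\int f\chi\,dm .
\]
Let $V(z)f$ be the solution of $u'''=(zu+f)m$ that vanishes to the right of
$\supp f$, and define
\[
 R(z)f=V(z)f+F_f(z)\psi(\cdot,z).
\]
Let $\cH=L^2(i\R,dy/2\pi)\oplus\C$, and let $Y$ be multiplication by $iy$ on the
first summand and by $0$ on the second. Let $\cH_0=H^2\oplus\C$, where $H^2$ is
the Hardy space of the left half-plane. Finally put
$Jf=(B_f|_{i\R},\sqrt c\,F_f(0))$.

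\begin{theorem}\label{thm:model}
The map $J$ extends to an isometry of $L^2(m)$ into $\cH_0$. For $\re z<0$ the
operator $R(z)$ extends boundedly to $L^2(m)$, and
\begin{equation}\label{eq:model}
 \ip{JR(z)f}{b}=\ip{(Y-z)^{-1}Jf}{b}\qquad\text{for all $b\in\cH_0$}.
\end{equation}
\end{theorem}

\begin{proof}
Let $f\in L^2_c$ and $u=R(z)f$. Taking brackets with $\theta$ and $\chi$ in
\eqref{eq:lagrange} gives $u''(-\infty)=0$ and $u'(-\infty)=-B_f(z)$. Taking
the bracket with $\bar u$ gives, for $\re z<0$,
\begin{equation}\label{eq:energy}
 2|\re z|\,\|u\|^2+|B_f(z)|^2+|F_f(z)|^2Q(\psi)(L-)=2\re\ip{f}{u}.
\end{equation}
Hence $\|R(z)\|\le1/|\re z|$, the functional $f\mapsto B_f(z)$ is bounded, and
$\re\ip{R(z)f}{f}\ge0$.

For distinct $z,\zeta<0$ and $g\in L^2_c$, let
$y=(R(z)f-R(\zeta)f)/(z-\zeta)-R(z)g$. Then $y'''=(zy+R(\zeta)f-g)m$ and
$Q(y)(L-)=0$, so $2|z|\|y\|^2+|y'(-\infty)|^2=2\re\ip{R(\zeta)f-g}{y}$. Letting
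$g\to R(\zeta)f$, we obtain
\begin{equation}\label{eq:resolvent}
 R(z)R(\zeta)=\frac{R(z)-R(\zeta)}{z-\zeta},\qquad
 B_{R(\zeta)f}(z)=\frac{B_f(z)-B_f(\zeta)}{z-\zeta}.
\end{equation}

We claim that $R(\zeta)$ is injective. Suppose $R(\zeta)h=0$. Take
$f_n\in L^2_c$ tending to $h$, and let $u_n=R(\zeta)f_n$. By \eqref{eq:energy}
and \eqref{eq:lagrange}, $Q(u_n)\to0$ pointwise. The $u_n$ converge, with two
derivatives, to a solution $u$. If $\supp m$ has at most two points, we simply
take $f_n=h$. Otherwise convergence holds because the norm of $L^2(m|_I)$, for
a suitable compact interval $I$, is a norm on the three-dimensional space of
homogeneous solutions. Now $u'''=hm$, $u=0$ on $\supp m$, and $Q(u)=0$. Hence
also $u'=0$ on $\supp m$. Since $u$ is quadratic in the gaps of the support, it
vanishes on the convex hull. So $h$ is carried by the first and last points of
$\supp m$, if these exist, and we may take $u=R(\zeta)h$. If the first point is
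not the last, then $h=0$ there, because $u''=0$ on both sides of it. At the
last point, $0=u=F_h(\zeta)\psi$ gives $h=0$. This proves the claim.

An injective operator with nonnegative real part has dense range. So
\eqref{eq:resolvent} gives $-zR(z)\to I$ strongly as $z\to-\infty$. For
$f\in L^2_c$, Herglotz's theorem now yields
\[
 r(z):=\ip{R(z)f}{f}=\int\frac{d\tau(y)}{iy-z},\qquad
 \tau\ge0,\quad\tau(\R)=\|f\|^2 .
\]
The function $r$ is analytic in $\Omega$. For imaginary $z\ne0$ we have
$Q(\psi)=0$, so the computation leading to \eqref{eq:energy} gives
$2\re r(z)=|B_f(z)|^2$. By \eqref{eq:c}, $\tau(\{0\})=c|F_f(0)|^2$. Thus
$d\tau=|B_f(iy)|^2dy/2\pi+c|F_f(0)|^2\delta_0$, and $\|Jf\|=\|f\|$. Also
$B_f\in H^2$, since $|B_f|^2\le2\re r$.

If $c>0$, then $L=\infty$ and $\int(\zeta R(\zeta)f+f)\,dm=0$. Together with
\eqref{eq:resolvent} this gives
\[
 JR(\zeta)f=(Y-\zeta)^{-1}Jf-\bigl(B_f(\zeta)/(iy-\zeta),\,0\bigr).
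\]
The last vector is orthogonal to $\cH_0$. This proves \eqref{eq:model} on the
negative axis, and by analyticity in the left half-plane.
\end{proof}

\section{The inverse spectral problem}\label{sec:inverse}

We first compare $\theta$ with an arbitrary product $\Theta$ as in
\eqref{eq:admissible}. The weight $1/\Theta(-\lambda)$ is suggested by the
varying weights of Hermite--Pad\'e approximation; compare \cite{lms}. The
notation $P$, $\cG$, $p_\sigma$, $N_\sigma$, $T$, $\ell$ and $\widehat h$ is
explained in Appendix~\ref{app:conv}.

\begin{lemma}\label{lem:majorant}
Fix a string and a point $x<L$. Let $\Theta\in\cP$ satisfy
$\int\omega^{K_0}\Theta(\lambda)^2\Theta(-\lambda)^{-1}d\mu\le C_0$, and put
\[
 \rho(z)=\log|\Theta(z)/\theta(x,z)|,\qquad v(z)=2\rho(z)-\rho(-z).
\]
Then there is a continuous subharmonic function $w\ge0$ on
$\C\setminus(-\infty,0]$ such that
\[
 |w-v^+|\le C\log D\qquad\text{off the real axis},
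\]
and $P[w]-w$ is a Green potential in the right half-plane. For given $K_0$ and
$C_0$, the constant $C$ is uniform.
\end{lemma}

\begin{proof}
Let $f(z)=\psi(x,z)\Theta(z)\bigl(\theta(-z)/\Theta(-z)\bigr)^{1/2}$, so that
$|f|^2=|G|^2e^v$. The factor multiplying $\psi$ is analytic in
$\C\setminus(-\infty,0]$. By the definition of $\chi$ and \eqref{eq:bounds},
\[
 |\chi(x,-\lambda)|\le\omega(\lambda)^{-C}\,
 \frac{|\theta(\lambda)|+|\theta'(\lambda)|}{\theta(-\lambda)}.
\]
So by \eqref{eq:jumps} the jump of $f$ is dominated by
\[
 \omega^{-C}\,\frac{|\theta(\lambda)|+|\theta'(\lambda)|}{\theta(-\lambda)^{1/2}}
 \cdot\frac{|\Theta(\lambda)|}{\Theta(-\lambda)^{1/2}}\,\mu .
\]
By \eqref{eq:tempered} and the Cauchy--Schwarz inequality, there is an integer
$K$ such that the jump $\varrho$ of $\omega^Kf$ has total variation at most $C$.
The function $e=\omega^Kf-\int d\varrho(\lambda)/(\lambda-z)$ is analytic in
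$\C\setminus(-\infty,0]$. Put $w=2\log^+|e|$. The estimate follows because the
Cauchy integral is at most $CD$, while $\log|\omega|$ and $\log|G|$ are
$O(\log D)$.

By the mean value estimates of Appendix~\ref{app:facts}, in the closed right
half-plane $w=o(|z|)$ at $\infty$ and $w=O(\log1/|z|)$ at $0$. Also
$\int w(iy)(1+y^2)^{-1}dy<\infty$. So $w\le P[w]$ by the
Phragm\'en--Lindel\"of principle. Every harmonic majorant of $w$ is nonnegative
and hence dominates $P[w]$. Thus $P[w]$ is the least one, and the Riesz
decomposition theorem applies.
\end{proof}

From now until Theorem~\ref{thm:unique} we consider two strings $(L_j,m_j)$ with
the same spectral data. We fix points $x_j<L_j$ and put $\alpha=4/9$.

\begin{proposition}\label{prop:growth}
The function $\rho(z)=\log|\theta_2(x_2,z)/\theta_1(x_1,z)|$ satisfies
$|\rho(z)|\le C|z|^\alpha+C\log D(z)$ for nonreal $z$.
\end{proposition}

\begin{proof}
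Let $\sigma$ be the counting measure of the zeros of $\theta_2(x_2,\cdot)$ minus
that of $\theta_1(x_1,\cdot)$, and let $p=p_\sigma$. In the right half-plane,
by \eqref{eq:B1},
\[
 \rho(-z)=P[p],\qquad v=2\rho(z)-\rho(-z)=P[p]-2\cG\sigma,
\]
and $v=p$ on the imaginary axis. By \eqref{eq:tempered},
Lemma~\ref{lem:majorant} applies to each string, with $\Theta$ the function
$\theta$ of the other. This gives $w_\pm=v^\pm+O(\log D)$, and positive
measures $\nu_\pm$ with $P[w_\pm]-w_\pm=2\cG\nu_\pm$. Since
$P[\log D]=O(\log D)$ and $w_\pm\ge0$,
\begin{equation}\label{eq:green}
 2\cG\nu_\pm\le P[p^\pm]+C\log D,\qquad
 \cG\sigma=\cG\nu_+-\cG\nu_-+O(\log D).
\end{equation}

Let $\sigma_\pm$ be the image under $\zeta\mapsto|\zeta|$ of the measure
$\cos(\arg\zeta)\,\nu_\pm$ restricted to $|\zeta|\ge1$. Write
$N_\pm=N_{\sigma_\pm}$. The convergence of the Green potentials gives
$N_\pm(r)\le Cr$. By \eqref{eq:B2}, it also gives
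$0\le\widehat{\cG\nu_\pm}-N_\pm\le C/r$ for $r\ge1$. Taking the angular mean in
\eqref{eq:green}, we find
\begin{equation}\label{eq:means}
 2N_\pm\le\widehat{P[p^\pm]}+Cr^\alpha,\qquad
 |N_\sigma-N_++N_-|\le Cr^\alpha
\end{equation}
for $r\ge1$. For $r\le1$ these hold trivially, because $N_\pm$ and $N_\sigma$
are $O(r)$.

Convolving the second inequality with $\ell$ and using \eqref{eq:B3}, we get
$|p-p_{\sigma_+}+p_{\sigma_-}|\le C|y|^\alpha$. Since $p_{\sigma_\pm}\ge0$, it
follows that $p^\pm\le p_{\sigma_\pm}+C|y|^\alpha$. Inserting this into the
first inequality and using \eqref{eq:B3} again gives
\[
 N_\pm\le TN_\pm+Cr^\alpha .
\]
By Lemma~\ref{lem:iterate}, $N_\pm\le Cr^\alpha$. Hence
$p_{\sigma_\pm}=\ell*N_\pm$ and $p$ are $O(|y|^\alpha)$. In the right
half-plane we conclude that $|\rho(-z)|\le C|z|^\alpha$ and
$|v|\le P[w_++w_-]+C\log D\le C|z|^\alpha+C\log D$.
\end{proof}

For $f\in L^2_c(m_j)$ and $b=(b_1,b_2)\in\cH_0$, put
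$b^*(z)=\overline{b_1(-\bar z)}$ and
\[
 \Gamma_{f,b}(z)=\ip{(Y-z)^{-1}J_jf}{b}+
 \begin{cases}0,&\re z<0,\\ B_f(z)\,b^*(z),&\re z>0.\end{cases}
\]
The first term is the Cauchy integral of $B_fb^*$ over $i\R$, plus a multiple of
$1/z$. By the Plemelj formula, $\Gamma_{f,b}$ is analytic in $\Omega$. By
\eqref{eq:jumps}, its jump is $F_f(\lambda)b^*(\lambda)\mu$. By dominated
convergence,
\begin{equation}\label{eq:limits}
 -z\Gamma_{f,b}(z)\to\sqrt c\,F_f(0)\bar b_2\quad(z\uparrow0),\qquad
 -z\Gamma_{f,b}(z)\to\ip{J_jf}{b}\quad(z\to\infty\text{ in }\Sigma),
\end{equation}
where $\Sigma$ is the sector $|\arg(-z)|\le9\pi/20$. Finally,
Lemma~\ref{lem:ode}(i) and \eqref{eq:bounds} show that, with
$\theta_j(z)=\theta_j(x_j,z)$,
\begin{equation}\label{eq:FPB}
 \max\Bigl(\Bigl|\frac{F_f(z)}{\theta_j(z)}\Bigr|,\;|\Psi_f(z)\theta_j(z)|,\;
 \Bigl|\frac{B_f(z)\theta_j(z)}{\theta_j(-z)}\Bigr|\Bigr)
 \le D^Ce^{C|z|^{1/3}} .
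\end{equation}

\begin{lemma}\label{lem:ranges}
The isometries $J_1$ and $J_2$ have the same range.
\end{lemma}

\begin{proof}
Let $b\in\cH_0$ be orthogonal to the range of $J_1$. By \eqref{eq:model},
$\Gamma_{f,b}\equiv0$ for all $f\in L^2_c(m_1)$. So $F_fb^*\mu=0$ and
$cF_f(0)\bar b_2=0$. If $m_1\ne0$, then for each $\lambda$ some $F_f(\lambda)$
is nonzero, because $\theta_1(x,\lambda)$ is close to $1$ at the left end of
$\supp m_1$. If $m_1=0$, then $(\mu,c)=(0,0)$. In both cases $b^*\mu=0$ and
$cb_2=0$.

For $g\in L^2_c(m_2)$, the function $\Gamma_{g,b}$ therefore has no jump, and is
analytic in $\C\setminus\{0\}$. By \eqref{eq:FPB} and the mean value estimates,
it has at most a pole at $0$ and zero exponential type at $\infty$. The pole is
excluded by \eqref{eq:limits}. As $\Gamma_{g,b}$ is bounded on the line
$\re z=-1$, it is constant. Now \eqref{eq:limits} gives $\ip{J_2g}{b}=0$. The
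opposite inclusion follows by symmetry.
\end{proof}

\begin{proposition}\label{prop:order}
For $j=1,2$, let $f_j,h_j\in L^2_c(m_j)$ be real, with
$\max\supp f_j\le\min\supp h_j$.
\begin{enumerate}
\item[(i)] Either $\Gamma_{f_2,J_1h_1}\equiv F_{f_2}\Psi_{h_1}$ or
$\Gamma_{f_1,J_2h_2}\equiv F_{f_1}\Psi_{h_2}$.
\item[(ii)] If $\ip{f_1}{h_1}=\ip{f_2}{h_2}=0$, then
$\ip{J_2f_2}{J_1h_1}=0$ or $\ip{J_1f_1}{J_2h_2}=0$.
\end{enumerate}
\end{proposition}

\begin{proof}
Define
\[
 E_1(z)=z\bigl(F_{f_2}(z)\Psi_{h_1}(z)-\Gamma_{f_2,J_1h_1}(z)\bigr)
 -\ip{J_2f_2}{J_1h_1},
\]
and define $E_2$ by exchanging the indices. Both terms in the parenthesis have
jump $F_{f_2}(\lambda)B_{h_1}(-\lambda)\mu$, so $E_1$ is analytic in
$\C\setminus\{0\}$. By \eqref{eq:FPB}, up to the factor $D^Ce^{C|z|^{1/3}}$,
\[
 |F_{f_2}\Psi_{h_1}|\le e^{\rho(z)},\qquad
 |B_{f_2}(z)B_{h_1}(-z)|\le e^{\rho(-z)-\rho(z)} .
\]
The remaining part of $\Gamma$ is $O(1/|\re z|)$. By
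Proposition~\ref{prop:growth} and the mean value estimates, $E_1$ has at most a
pole at $0$, and $\log|E_1|\le C|z|^\alpha$ for large $z$. By \eqref{eq:c} and
\eqref{eq:limits}, $E_1(z)\to-\ip{J_2f_2}{J_1h_1}$ as $z\uparrow0$. So $E_1$ is
entire, with this value at $0$. The same applies to $E_2$.

Since $V(z)f_j$ vanishes on $\supp h_j$, Theorem~\ref{thm:model} gives
\begin{equation}\label{eq:rankone}
 \Gamma_{f_j,J_jh_j}(z)=\ip{R_j(z)f_j}{h_j}=F_{f_j}(z)\Psi_{h_j}(z),
 \qquad\re z<0 .
\end{equation}
Group the product $z^2F_{f_1}F_{f_2}\Psi_{h_1}\Psi_{h_2}$ in the two possible
ways. By \eqref{eq:limits}, as $z\to\infty$ in $\Sigma$,
\[
 (E_1+o(1))(E_2+o(1))=\ip{f_1}{h_1}\ip{f_2}{h_2}+o(1).
\]
So $\min(|E_1|,|E_2|)$ is bounded in $\Sigma$. By Lemma~\ref{lem:tracts} one of
the functions, say $E_1$, is constant. This is (i). In the situation of (ii),
if this constant is not zero, then $E_2\to0$ in $\Sigma$. Its order is less
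than $1/2$, so $E_2\equiv0$, and in particular $E_2(0)=0$.
\end{proof}

\begin{theorem}[Uniqueness]\label{thm:unique}
Two strings with the same spectral data are translates of each other.
\end{theorem}

\begin{proof}
By Lemma~\ref{lem:ranges}, $U=J_2^{-1}J_1$ is unitary. If one of the measures is
zero, then so is the other, and we are done. So assume that they are not.

By a \emph{cut} we mean an interval $(-\infty,x)$ or $(-\infty,x]$ with $x<L$.
Let $I_1,I_2$ be cuts. Apply Proposition~\ref{prop:order}(ii) to all $f_j$
carried by $I_j$ and all $h_j$ vanishing on $I_j$. It shows that one of the
spaces $UL^2(m_1|_{I_1})$ and $L^2(m_2|_{I_2})$ contains the other. The spaces
$L^2(m_j|_I)$, together with $\{0\}$ and $L^2(m_j)$, form a maximal chain of
closed subspaces, since this chain is complete and its gaps are
one-dimensional. Hence $U$ maps the first chain onto the second.

Let $I_1,I_2$ be corresponding cuts. Assume that there is mass to the right of
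them, or that both end with a last atom of the string. These cuts exhaust the
masses. Let $h_j$ range over real functions in $L^2_c$ that vanish on $I_j$ in
the first case, and are carried by the last atom in the second. By
Proposition~\ref{prop:order}(i), after exchanging the indices if necessary,
$\Gamma_{f_2,J_1h_1}=F_{f_2}\Psi_{h_1}$ for all $h_1$ and all real
$f_2\in L^2_c$ carried by $I_2$. On the other hand, \eqref{eq:rankone} extends
by continuity to all $f_1\in L^2(m_1|_{I_1})$. So for $z<0$ the left side
equals $F_{U^{-1}f_2}\Psi_{h_1}$. For nonzero $h_1\ge0$ we have $\Psi_{h_1}>0$.
Therefore
\[
 U\bigl(\theta_1(\cdot,z)1_{I_1}\bigr)=\theta_2(\cdot,z)1_{I_2}.
\]
The first two Taylor coefficients give $U1_{I_1}=1_{I_2}$ and
$U(q_11_{I_1})=q_21_{I_2}$. Hence
\[
 m_1(I_1)=m_2(I_2),\qquad\int_{I_1}q_1\,dm_1=\int_{I_2}q_2\,dm_2 .
\]

In particular the total masses agree. Let $\xi_j(s)$ be the position as a
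function of the accumulated mass $s$, and let
\[
 \eta_j(s)=\int_0^sq_j(\xi_j(t))\,dt
 =\frac12\Bigl(s\int_0^s\xi_j^2-\Bigl(\int_0^s\xi_j\Bigr)^2\Bigr).
\]
These functions agree at the masses of the cuts and are affine in between, so
$\eta_1=\eta_2$. Almost everywhere,
\[
 \sqrt{2(s\eta_j'-\eta_j)}=s\xi_j-\int_0^s\xi_j
 =s^2\frac{d}{ds}\Bigl(\frac1s\int_0^s\xi_j\Bigr).
\]
So $\xi_1-\xi_2$ is constant. After a translation, $m_1=m_2$ and $U$ is the
identity.

Now $B_f$ and $R(z)f$ are the same for the two strings when $z<0$. So
$\chi_1=\chi_2$ and $\psi_1=\psi_2$ at a point of the support lying to the left
of both $L_j$. For small $z<0$, the definition of $\chi$ and the relation
$[\psi,\theta]=1$ show that the first two derivatives of the $\psi_j$ also agree
there. So $\psi_1=\psi_2$ on their common domain. Since $\psi_j$ is positive and
tends to $0$ at a finite $L_j$, we get $L_1=L_2$.
\end{proof}

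For existence we approximate by regular strings. Mass escaping to $-\infty$
could leave an extra entire factor in the limit, as in \cite{eckhardt}, and the
task is to exclude it.

\begin{theorem}[Existence]\label{thm:exist}
Let $c\ge0$, and let $\mu$ be a locally finite positive measure on $(0,\infty)$
satisfying \eqref{eq:admissible}. Then $(\mu,c)$ is the spectral data of a
string.
\end{theorem}

\begin{proof}
If $\mu$ has bounded support, then by \eqref{eq:admissible}
\[
 W(z)=\int\frac{d\mu(\lambda)}{\lambda-z},\qquad
 Z(z)=-\frac cz+\int\frac{W(-\lambda)\,d\mu(\lambda)}{\lambda-z}
\]
are Stieltjes functions. Partial fractions show that they satisfy
\eqref{eq:ZW}, so Theorem~\ref{thm:regular} gives the string. In the remaining
case, let $(L_n,m_n)$ be the regular string obtained in this way from
$\mu_n=\mu|_{(0,n]}$ and $c$. We pass to subsequences without comment.

\emph{Normalization.} Choose $\delta>0$ with $\mu((0,1/(2\delta)])>0$, and let
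$n\ge1/(2\delta)$. There is a point $x_n<L_n$ with $q_n(x_n)=\delta$. Otherwise
the zeros of $\theta_n(x,\cdot)$ would exceed $1/\delta$ for all $x<L_n$. The
string cut off at length $x$ has $\psi''(x-)=1/\theta_n(x,z)$, so its spectral
measure is carried by these zeros. Letting $x\uparrow L_n$ in
Theorem~\ref{thm:regular}, we would get $\mu_n((0,1/\delta))=0$.

Put $s_n=G_n(x_n,-1)^{-1/2}$. Use $s_n(x-x_n)$ as the new coordinate, and divide
all masses by $s_n^2$. This leaves $\theta$ and $q$ unchanged, and multiplies
$\psi$ by $s_n^2$ and $\chi$ by $s_n$. Keeping the old notation, we have strings
with
\[
 q_n(0)=\delta,\qquad G_n(0,-1)=1,\qquad
 \text{spectral data }(s_n\mu_n,\,s_n^2c).
\]
All uniform estimates at $x=0$ now hold with constants independent of $n$. For
$0<\lambda\le1/(2\delta)$ we have $\theta_n(0,\lambda)\ge1/2$ and
$\theta_n(0,-\lambda)\le e^{1/2}$. So \eqref{eq:tempered} shows that $s_n$ is
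bounded, and we may assume $s_n\to s\ge0$.

\emph{No zeros escape.} Let $\sigma_n$ and $\sigma$ count the zeros of
$\theta_n(0,\cdot)$ and of the function $\Theta$ in \eqref{eq:admissible}.
Lemma~\ref{lem:majorant} applies with constants independent of $n$. With
$p=p_\sigma-p_{\sigma_n}$, it gives
\[
 P[p]-2\cG\sigma+2\cG\sigma_n=v\le P[p^+]+C\log D .
\]
Since $p^-\le p_{\sigma_n}$, we obtain
$2\cG\sigma_n\le2\cG\sigma+P[p_{\sigma_n}]+C\log D$. Take angular means for
$r\ge1$, and use $N_{\sigma_n}\le\delta r$ for $r\le1$. The result is
\[
 N_{\sigma_n}\le TN_{\sigma_n}+N_\sigma+C\min(r,r^\alpha).
\]
By Lemma~\ref{lem:iterate},
$\int_r^\infty d\sigma_n/\lambda\le N_{\sigma_n}(r)/r\to0$ as $r\to\infty$,
uniformly in $n$. So $\theta_n(0,\cdot)$ converges to a function in $\cP$ whose
reciprocal zeros sum to $\delta$.

\emph{The limiting string.} By \eqref{eq:Lambda},
$m_n((-\infty,0))\le\theta_n''(0,-1)\le e^\delta$, and the second moments of
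these left parts equal $2\delta$. So the left parts converge weakly on
$(-\infty,0]$. The parts in $[0,L_n)$ converge in the sense of
Section~\ref{sec:strings}. By \eqref{eq:Lambda} they have $Z(-1)\ge1$, so the
limit has length $L>0$. We obtain a pair $(L,m)$, which is a string or the null
string.

By \eqref{eq:bounds} and Montel's theorem, $\theta_n,\psi_n,\chi_n$ converge to
solutions $\theta_*,\psi_*,\chi_*$ of the limiting equations, with
$[\psi_*,\theta_*]=1$. For $z<0$ the solution $\psi_*$ is decaying, by
Theorem~\ref{thm:regular}. Since $|\theta_*|\le e^{\delta|z|}$ for $x\le0$,
Lemma~\ref{lem:ode} gives $\theta_*=g(z)\theta$ with $g$ entire. As
$\theta_*(0,\cdot)$ and $\theta(0,\cdot)$ are in $\cP$, so is $g$. The limit is
not the null string, for then $\psi_*$ and $\theta_*$ would be constant in $x$
and their bracket would vanish. Hence $\psi_*=\psi/g$.

Take a point $x$ that is not an atom of $m$. By Lemma~\ref{lem:jump}, the jump
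of $\psi_*^{(i)}(x,\cdot)$ is $s\chi_*^{(i)}(x,-\lambda)\mu$. Suppose
$g(\lambda)=0$. Then $\theta_*(\cdot,\lambda)=0$, and hence
$\chi_*(\cdot,-\lambda)=0$. So these jumps have no atom at $\lambda$, and
$(z-\lambda)\psi_*^{(i)}(x,z)\to0$ as $z\to\lambda$ vertically. Since
$\theta_*^{(i)}(x,z)=O(z-\lambda)$, this contradicts $[\psi_*,\theta_*]=1$.
Thus $g\equiv1$. It follows that $(L,m)$ has spectral measure $s\mu$, and that
$q(0)=\delta$, so $m\ne0$.

\emph{The constant.} By \eqref{eq:chi0} and \eqref{eq:admissible}, the functions
$|\chi_n(0,-\lambda)|$ have a common $\mu$-integrable majorant on
$(0,\varepsilon]$. So \eqref{eq:psi0} shows that
$-z\psi_n(0,z)-s_n^2c\to0$ as $z\uparrow0$, uniformly in $n$. The spectral data
of $(L,m)$ are therefore $(s\mu,s^2c)$. Since $m\ne0$,
Theorem~\ref{thm:unique} shows that they are not $(0,0)$. So $s>0$, and undoing
the scaling gives a string with data $(\mu,c)$.
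\end{proof}

Theorems~\ref{thm:mu}, \ref{thm:unique} and~\ref{thm:exist} together prove the
result stated in the introduction.

\begin{remark}\label{rem:approx}
When $\mu$ has unbounded support, the proof also shows that the string is a
vague limit on $(-\infty,L)$ of translates of strings with data
$(\mu|_{(0,n]},c)$, and that $L\le\liminf L_n$ for these translates.
\end{remark}

\section{Three special cases}\label{sec:special}

The first is Krein's theorem for the cubic string.

\begin{corollary}\label{cor:krein}
The map $(L,m)\mapsto Z$ is a homeomorphism from the regular strings onto the
Stieltjes functions, with the topology of locally uniform convergence on
$\Omega$.
\end{corollary}

\begin{proof}
By Theorem~\ref{thm:regular}, the map is continuous and onto, and $Z$ determines
$W$ and hence $(\mu,c)$. So two strings with the same $Z$ differ by a
translation. A translation by $l$ adds $l$ to $W$, so $l=0$. The inverse map is
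continuous by compactness, since $Z(-1)\to\infty$ at the null string.
\end{proof}

The second is the problem of \cite{kls}, namely \eqref{eq:problem} with
$L=\infty$ and $\phi''(\infty)=0$. Let $m\ne0$ satisfy
$\int(1+x^2)\,dm<\infty$. Let $M$ be its total mass, which is called $2M$ in
\cite{kls}, and let $A(z)=\theta''(\infty,z)$. The eigenvalues are the zeros of
$A$.

\begin{corollary}\label{cor:neumann}
The zeros of $A$ are simple and of the form $0<\lambda_1<\lambda_2<\cdots$,
including $0$. The numbers $b_k=\theta'(\infty,\lambda_k)/A'(\lambda_k)$ are
negative, and
\[
 \sum_k\frac1{\lambda_k}=\frac1{4M}\iint(x-y)^2\,dm(x)\,dm(y).
\]
The map $m\mapsto(M,\{\lambda_k\},\{b_k\})$ is a bijection from such measures,
modulo translations, onto all finite or infinite sets of data with
\[
 M>0,\qquad0<\lambda_1<\lambda_2<\cdots,\qquad\sum1/\lambda_k<\infty,
 \qquad b_k<0 .
\]
\end{corollary}

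The third is the Dirichlet-like problem, with $L=0$ and $\phi(0-)=0$.

\begin{corollary}\label{cor:dirichlet}
The map $m\mapsto\mu$ is a bijection from the positive measures on
$(-\infty,0)$ with $\int x^2\,dm<\infty$ onto the measures
$\sum\mu_k\delta_{\lambda_k}$ with $\mu_k>0$, distinct $\lambda_k>0$ and
$\sum1/\lambda_k<\infty$. The $\lambda_k$ are the zeros of $A(z)=\theta(0-,z)$,
and $\sum1/\lambda_k=\frac12\int x^2\,dm$.
\end{corollary}

\begin{proof}[Proof of Corollaries~\ref{cor:neumann} and~\ref{cor:dirichlet}]
Let $\varphi_0=1$ in the first case and $\varphi_0=x^2/2$ in the second. Let
$\tau$ be the right side of the asserted formula for $\sum1/\lambda_k$. The
Volterra equation
\[
 \varphi(x,z)=\varphi_0(x)-\frac z2\int_{(x,L)}(t-x)^2\varphi(t,z)\,dm(t)
\]
defines a nonzero solution of $(E_z)$ that is entire in $z$ and decaying for
$z<0$. Letting $x\to L$ gives $[\varphi,\theta]=A$, so $\psi=\varphi/A$. By
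\eqref{eq:jumps}, the positive zeros of $A$ are simple, and $\mu$ consists of an
atom $\mu_k$ at each of them. Comparing residues and using
$\chi'(-\infty)=-1$, we find $\mu_k=\varphi'(-\infty,\lambda_k)/A'(\lambda_k)$.
In the first case this means that $-b_k$ is the number $\mu_k$ of the reflected
measure, which has the same $A$.

As in Lemma~\ref{lem:theta}, $A$ is a limit of polynomials with nonnegative
zeros. Its expansion is $-Mz(1-\tau z+\cdots)$ in the first case and
$1-\tau z+\cdots$ in the second. Hence $\sum1/\lambda_k\le\tau$, with equality
for finite strings. Injectivity follows from Theorem~\ref{thm:unique}.

Conversely, data of the stated kind, with $c=1/M$ or $c=0$, satisfy
\eqref{eq:admissible} with $\Theta=\prod(1-z/\lambda_k)$. If they are finite,
they belong to a finite string by Proposition~\ref{prop:finite}. Otherwise, by
Remark~\ref{rem:approx}, their string is a limit of translates of finite strings
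with $\tau_n\le\sum1/\lambda_k$. If $c>0$, then $L=\infty$ and $m(\R)=M$ by
\eqref{eq:c}, and Fatou's lemma gives $\tau\le\sum1/\lambda_k$. If $c=0$,
Fatou's lemma applied to $\tau_n=\frac12\int(L_n-x)^2\,dm_n$ gives $L<\infty$
and the same inequality. So the string is in the required class, and the formula
for $\sum1/\lambda_k$ holds.
\end{proof}

\begin{remark}
The DP spectral problem is $\phi'-\phi'''=z\tilde m\phi$ on the real $\xi$-axis.
The substitution $x=-e^{-\xi}$, $\theta=e^{-\xi}\phi$, $dm=e^{2\xi}d\tilde m$
turns it into \eqref{eq:problem} with $L=0$, and $\int x^2\,dm=\tilde m(\R)$.
So Corollary~\ref{cor:dirichlet} extends the bijection of \cite{ls} from
finitely many peakons to all finite positive momentum measures. In both
corollaries, the size of the residues is not restricted at all.
\end{remark}

\appendix

\section{Facts about analytic and subharmonic functions}\label{app:facts}

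A \emph{Stieltjes function} is a function
$a+\int_{[0,\infty)}d\nu(\lambda)/(\lambda-z)$ on $\Omega$, with $a\ge0$,
$\nu\ge0$ and $\int d\nu/(1+\lambda)<\infty$. The rational ones are dense. A
finite pointwise limit of Stieltjes functions on the negative axis is a
Stieltjes function, and the convergence is locally uniform on $\Omega$.

A locally uniform limit of functions in $\cP$ has the form $e^{-\gamma z}\Theta$
with $\gamma\ge0$ and $\Theta\in\cP$. Here $\gamma=0$ if the tails of the sums
$\sum1/\kappa_k$ are uniformly small. An entire function of order less than
$1/2$ that is bounded on a ray is constant. So is one of zero exponential type
that is bounded on a line. See \cite{levin} for these facts.

By the \emph{mean value estimates} we mean the following. A subharmonic function
is at most its mean over the disc with centre $z$ and radius $|z|/2$. Over such
discs the means of $\log D$ and $\log^+(1/|\re\zeta|)$ are
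$O(\log(|z|+1/|z|))$. For $\Theta\in\cP$, Jensen's formula shows that the mean
of $\bigl|\log|\Theta|\bigr|$ is $o(|z|)$ as $z\to\infty$.

Let $\cA$ consist of $0$ and the zero-free analytic functions on $\Omega$ that
are positive on the negative axis and satisfy $|\arg f|\le2\pi$. This class
contains the quotients of Stieltjes functions and is closed under locally
uniform limits.

\begin{lemma}\label{lem:harnack}
There is an absolute constant $C$ such that every nonzero $f\in\cA$ satisfies
$\bigl|\log|f(z)/f(-1)|\bigr|\le C\log D(z)$ for nonreal $z$. For $z<0$ the same
holds with $1/\omega(|z|)$ in place of $D(z)$.
\end{lemma}

\begin{proof}
Apply the Schwarz--Pick lemma to $\log f$, which maps $\Omega$ into a strip. The
right sides bound the hyperbolic distance in $\Omega$ from $-1$ to $z$.
\end{proof}

A function $f$ that is analytic off the real axis in some open set has
\emph{jump} $\varrho$, a locally finite measure, if
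$f-\int_Id\varrho(\lambda)/(\lambda-z)$ continues analytically across the
interior of $I$ for every compact real interval $I$ in that set. The jump is
unique, and multiplying $f$ by an analytic function multiplies the jump by that
function.

\begin{lemma}\label{lem:jump}
Let $\Delta\supset\Delta'\supset\Delta''$ be closed concentric discs of
different radii, centred on $\R$. Suppose that $f$ has a real jump $\varrho$
near $\Delta$, that $|f|\le C_0|\im z|^{-K}$ on $\Delta$, and that
$\varrho^-(\Delta)\le C_0$. Then $|\varrho|(\Delta')\le CC_0$, and
$|f-\int_{\Delta'}d\varrho/(\lambda-z)|\le CC_0$ on $\Delta''$. Here $C$ depends
only on the integer $K\ge1$ and the discs.

Suppose that $f_n\to f$ off the real axis, with a common local bound
$C|\im z|^{-K}$, and that their jumps are locally bounded in total variation and
converge vaguely. Then the limit of the jumps is the jump of $f$.
\end{lemma}

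\begin{proof}
Let $\Delta\cap\R=[a,b]$ and $h(z)=((z-a)(b-z))^{K+1}$. Then
$\int_a^bh\,d\varrho=-\frac1{2\pi i}\oint_{\partial\Delta}hf\,dz$, which gives
the first bound. The remainder is analytic inside $\Delta'$ and
$O(|\im z|^{-K})$. It is therefore bounded on $\Delta''$, by the mean value
inequality for the logarithm of its modulus. For the last statement, apply
Montel's theorem to the remainders.
\end{proof}

\begin{lemma}\label{lem:tracts}
Let $E_1,E_2$ be entire, with $\log|E_j|\le C(1+|z|)^{4/9}$. If
$\min(|E_1|,|E_2|)$ is bounded in the sector $|\arg(-z)|\le9\pi/20$, then one of
the two functions is constant.
\end{lemma}

\begin{proof}
We use the Carleman--Tsuji inequality \cite[Theorem~III.68]{tsuji}. Let $E$ be a
nonconstant entire function, and consider a component of the set $\{|E|>C_0\}$.
Let $\vartheta(t)$ be its angular measure on the circle $|z|=t$, with
$\vartheta(t)=\infty$ if it contains the whole circle. Then, for large $r$,
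\[
 \log\log\max_{|z|=r}|E|\ge\pi\int_{r_0}^{r/2}\frac{dt}{t\vartheta(t)}-C .
\]
Suppose that neither $E_j$ is constant, and let $C_0$ bound the minimum in the
sector. If $\vartheta_1(t)=\infty$, then $\vartheta_2(t)\le11\pi/10$, and vice
versa. Otherwise both are at most $2\pi$. So
$\pi/\vartheta_1+\pi/\vartheta_2\ge10/11$. Adding the two inequalities gives
$\frac89\log r\ge\frac{10}{11}\log r-C$, which is false for large $r$.
\end{proof}

\section{Convolution formulas}\label{app:conv}

In the right half-plane, let $P[h]$ be the Poisson integral of a function $h$
given on the imaginary axis, regarded as a function of $y$. Let
\[
 \cG\nu(z)=\int\log\Bigl|\frac{z+\bar\zeta}{z-\zeta}\Bigr|\,d\nu(\zeta),\qquad
 \widehat h(r)=\frac1\pi\int_{-\pi/2}^{\pi/2}h(re^{i\varphi})\cos\varphi\,d\varphi
\]
be the Green potential and the angular mean. We have
$P[\log D]=-\log|\omega|=O(\log D)$, and $P[|y|^\alpha]\le C|z|^\alpha$ for
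$0<\alpha<1$. Put
\[
 k(t)=\tfrac12\log(1+t^2),\qquad
 \ell(t)=\tfrac14\log(1+t^2)-\frac{t^2}{(1+t^2)^2},
\]
so that $|\ell|\le3k$. Write $(f*g)(r)=\int_0^\infty f(r/t)g(t)\,dt/t$, and let
$Tg=\frac1{2\pi}k*g$. For a measure $\sigma$ on $(0,\infty)$ with
$\int d|\sigma|/\lambda<\infty$, let
\[
 p_\sigma(y)=\int k(y/\lambda)\,d\sigma(\lambda),\qquad
 N_\sigma(r)=\int\min(r/\lambda,\lambda/r)\,d\sigma(\lambda).
\]

\begin{lemma}
If $\sigma$ counts the zeros of $\Theta\in\cP$, then for $\re z>0$
\begin{equation}\label{eq:B1}
 \log|\Theta(iy)|=p_\sigma(y),\quad\log|\Theta(-z)|=P[p_\sigma],\quad
 \log|\Theta(z)|=P[p_\sigma]-\cG\sigma .
\end{equation}
For a measure $\nu$ with convergent Green potential,
\begin{equation}\label{eq:B2}
 \widehat{\cG\nu}(r)=\int\min(r/|\zeta|,|\zeta|/r)\cos(\arg\zeta)\,d\nu(\zeta).
\end{equation}
For any $\sigma$ as above and $0<s<2$,
\begin{equation}\label{eq:B3}
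 p_\sigma=\ell*N_\sigma,\qquad\widehat{P[p_\sigma]}=2TN_\sigma,\qquad
 Tr^s=\frac{r^s}{4s\sin(\pi s/2)} .
\end{equation}
\end{lemma}

\begin{proof}
It suffices to consider a unit point mass. Then \eqref{eq:B1} is immediate, and
\eqref{eq:B2} is the first term in the Fourier expansion of the Green function.
For \eqref{eq:B3}, take the Mellin transform $\int_0^\infty h(r)r^{-s-1}dr$. For
$0<s<1$, the transforms of $\log|1+re^{i\varphi}|$ and $\min(r,1/r)$ are
\[
 \frac{\pi\cos s\varphi}{s\sin\pi s}\qquad\text{and}\qquad\frac2{1-s^2}.
\]
Hence that of $k$ is $\pi/(2s\sin(\pi s/2))$, which remains valid for $0<s<2$.
That of $\ell=\frac12(1-(t\,d/dt)^2)k$ is $(1-s^2)/2$ times this. That of the
angular mean of $\log|1+z|$ is $1/(s(1-s^2)\sin(\pi s/2))$. The three identities
follow.
\end{proof}

\begin{lemma}\label{lem:iterate}
Suppose that $0\le N(r)\le Cr$ and $N\le TN+e$ with $e\ge0$. Then
$N\le\sum_{j\ge0}T^je$. If $e\le Cr^{4/9}$, this sum is at most $C'r^{4/9}$. If
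$e\le Cr$ and $e=o(r)$ at infinity, the sum is $o(r)$ at infinity.
\end{lemma}

\begin{proof}
The operator $T$ is positive and $Tr=r/4$. So $T^jN\to0$, and iteration gives
the first claim. The second follows from \eqref{eq:B3}, since
$\frac{16}9\sin\frac{2\pi}9>\frac{16}9\cdot\frac35>1$. For the third, each
$T^je$ is $o(r)$ by dominated convergence, and $T^je\le C4^{-j}r$.
\end{proof}

\end{document}
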